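\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}

\newcommand{\caA}{\mathcal A}
\newcommand{\caH}{\mathcal H}
\newcommand{\caI}{\mathcal I}
\newcommand{\caJ}{\mathcal J}
\newcommand{\caL}{\mathcal L}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\sfR}{\mathsf R}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[A gapped phase without commuting Hamiltonians]{Flux insertion and a gapped phase of spins that contains no commuting Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
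Chiral phases are not expected to contain Hamiltonians with commuting local terms, but the obstruction cancels when a phase is stacked with its time reverse. We show that in three dimensions there is an obstruction that no stacking can cancel. We construct a translation invariant, time-reversal invariant, finite range spin Hamiltonian on $\bbZ^3$ with a stable spectral gap. Its ground state, stacked with any other state, is not in the phase of any finite range commuting Hamiltonian. No symmetry is imposed on the phase. The obstruction is the braiding of two anyons that are created by flux insertion in distant planes.
\end{abstract}

\section{Introduction}

When the local terms of a lattice Hamiltonian commute, they can be diagonalized one at a time. The ground state is then described by a list of local constraints, and an excitation by the constraints that it violates. Much of what is known about topological phases comes from such models. They include the quantum double and string-net models \cite{Kitaev03,LevinWen} in two dimensions and the fracton models \cite{Haah11,VHF} in three. It is therefore a basic question which gapped phases contain a commuting Hamiltonian.

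The known obstructions are chiral. Commuting models have no thermal Hall conductance \cite{Kitaev06,KSp}. If charge is conserved and the sites are finite dimensional, they have no electric Hall conductance either \cite{KF,ZLB}. See \cite{BDF} for frustration-free free fermions, and \cite{DeMarcoWen} for a way around the electric obstruction using rotors. Both quantities are additive under stacking and odd under time reversal, so they vanish for the double $\omega\otimes\bar\omega$ of a state $\omega$. In two dimensions, the double of any modular anyon theory is indeed realized by a string-net model. This suggests the following question.
\begin{quote}
\emph{Does every gapped phase contain a commuting Hamiltonian once it is stacked with its time reverse, or with some other phase?}
\end{quote}
For topological orders, a positive answer is recorded as an unproved belief in \cite{Yi}. A related conjecture is that networks of topological defects describe all gapped phases \cite{Aasen}.

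In this article we show that the answer is negative in three and more dimensions. The commuting Hamiltonian that we exclude is not assumed to have any symmetry, to be periodic, to satisfy local topological order, or to have finite dimensional sites. The state used for stacking is arbitrary. Our example has anyons that are tied to planes, so it leaves the question open in two dimensions and for phases described by a topological field theory.

The idea comes from the work of Bachmann, Corbelli, Fraas and Ogata \cite{BCFO}, which builds on \cite{BBDFanyon,KS20}. Inserting a flux quantum in a gapped ground state produces an anyon, and the braiding phase of this anyon is the exponential of the Hall conductance. In \cite{BCFO} this identity is used to prove that the conductance is rational. We use it to trade a quantity that needs a symmetry for one that does not. Conductances can be cancelled by stacking, and they lose their meaning when charge conservation is broken. An anyon, once it exists, survives both operations.

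Our model conserves charges in every horizontal plane. The Hall conductance between two planes is exponentially small in their distance, but it is not zero. Hence two strings that pass each other at an arbitrarily large distance have a nontrivial braiding phase. We prove that in a commuting model this phase is exactly $1$ beyond a finite distance.

Braiding with exponential tails was predicted for quantum Hall multilayers \cite{QJM,NPS}. The closest earlier work is that of Ma, Shirley, Cheng, Levin, McGreevy and Chen \cite{Ma}, who found it in Chern--Simons theories with infinitely many components and argued that these lie outside the class of foliated fracton phases. Our starting point is a rotor model of this kind. It is a Villain gauge theory \cite{SG,FS} in which one difference operator is modified as in models with exponential symmetries \cite{WCF,DCY}. Related models with infinite dimensional sites appear in \cite{HanChen,CV}. Most of our work goes into replacing the rotors by spins while keeping the gap. Stability theorems for commuting Hamiltonians \cite{BHM,BH} cannot apply here, and we prove a substitute that starts from approximate local tests of the ground state.

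\section{Setting and results}

Each site $v\in\bbZ^3$ carries a separable Hilbert space. We speak of a \emph{spin system} if these spaces have a fixed finite dimension. For finite $X$, $\caA_X$ is the algebra of all bounded operators on the sites in $X$, and $\caA$ is the norm closure of the union of these algebras. States are assumed to be normal on each $\caA_X$. A fixed product vector state defines conditional expectations $\bbE_X:\caA\to\caA_X$, and $\|O-\bbE_X O\|\le 2\dist(O,\caA_X)$. Balls $B_r(v)$ refer to the $l^\infty$ distance. We write $\ee(t)=e^{2\pi i t}$.

For $O\in\caA$ and $p\in\mathbb N$, let
$$
\|O\|_{v,p}=\|O\|+\sup_{r\ge0}\,(1+r)^p\dist(O,\caA_{B_r(v)}).
$$
A family $(O_v)$ indexed by a set of sites has \emph{profile} $(C_p)$ if $\|O_v\|_{v,p}\le C_p$ for all $v$ and $p$. The standard estimates for such families are collected in Appendix~\ref{app:locality}.

\subsection{Gapped ground states and phases}
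An interaction of range $r$ is a family of self-adjoint $h_v\in\caA_{B_r(v)}$, and $H=\sum_v h_v$. It is \emph{commuting} if $[h_v,h_w]=0$ for all $v,w$. A state $\omega$ is a \emph{gapped ground state} if, for some $g>0$ and all local $O$,
\begin{equation}\label{eq:gap}
\omega(O^*[H,O])\ge g\big(\omega(O^*O)-|\omega(O)|^2\big).
\end{equation}
For a spin system with a uniformly bounded interaction such a state is pure \cite{Tasaki}. We let $\caA$ act on the GNS space, whose cyclic vector is $\Omega$.

Two states are \emph{in the same phase} if they differ by an automorphism $\alpha$ with the following property: $\alpha$ and $\alpha^{-1}$ map all families with a given profile to families with a common profile. This includes the spectral flow along a gapped path of Hamiltonians \cite{BMNS,MoonOgata}, as well as all quantum cellular automata. Ancillas will be covered by stacking.

\subsection{Strings and their braiding}
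Let $\caL=\{v_n:n\in\bbZ\}$ be a lattice line. Let $G_n(t)$, $t\in[0,1]$, be self-adjoint, norm continuous in $t$, and localized at $v_n$ with a profile independent of $t$. Define unitaries by
$$
\partial_tW_s(t)=iW_s(t)\sum_{|n|\le s}G_n(t),\qquad W_s(0)=1,
$$
and put $W_s=W_s(1)$. As $s\to\infty$, $\Ad W_s$ converges pointwise to an automorphism $\beta$.

\begin{defn}
The sequence $W=(W_s)$ is a \emph{string for $\omega$ along $\caL$} if $\omega\circ\beta=\omega$.
\end{defn}

Thus $W_s$ creates excitations only near its two ends. For $m\ge0$ consider the lines
$$
\caL_1=\{(0,n,m):n\in\bbZ\},\qquad \caL_2=\{(n,0,0):n\in\bbZ\}.
$$
We say that strings $W^1,W^2$ along these lines \emph{cross at distance $m$}. Their braiding phase is
\begin{equation}\label{eq:theta}
\theta(W^1,W^2)=\lim_{s\to\infty}\omega\big((W^2_s)^*(W^1_s)^*W^2_sW^1_s\big),
\end{equation}
whenever the limit exists.

\subsection{Results}
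The first theorem restricts the braiding in commuting models.

\begin{thm}[Locality of braiding]\label{thm:commuting}
Let $\omega$ be a gapped ground state of a commuting interaction of finite range. For every profile there is $m_0$ such that any two strings for $\omega$ with this profile that cross at distance $m\ge m_0$ have $\theta(W^1,W^2)=1$.
\end{thm}

The second theorem shows that a gap alone does not impose this restriction.

\begin{thm}[Braiding at every distance]\label{thm:model}
There are a spin system on $\bbZ^3$, a translation invariant interaction $h$ of range $1$ that is real in a product basis, an integer $\ell$ and $g>0$ with the following properties.
\begin{enumerate}
\item[(i)] On the torus $(\bbZ/L)^3$ with $L$ large, the lowest $(2^{\ell L}-1)^2$ eigenvalues of $H$ lie in an interval of length $O(L^{-\infty})$, and the rest of the spectrum lies at least $g$ above them. This remains true after adding any interaction of range $R$ whose terms have norm at most $\varepsilon_R$, where $\varepsilon_R>0$ does not depend on $L$.
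\item[(ii)] As $L\to\infty$, all these low energy states of $H$ converge to one translation invariant gapped ground state $\omega$.
\item[(iii)] For every $m\ge0$ there are strings for $\omega$ that cross at distance $m$, have a profile independent of $m$, and satisfy
$$
\theta(W^1,W^2)=\ee(2^{-\ell m-1}).
$$
\end{enumerate}
\end{thm}

The integer $\ell$ and the dimension of the spins are large, and we do not estimate them. The two theorems together answer the question in the introduction.

\begin{thm}[A phase without commuting Hamiltonians]\label{thm:main}
Let $\omega$ be the state of Theorem~\ref{thm:model}, and let $\omega'$ be any state of any lattice system on $\bbZ^3$. Then no gapped ground state of a commuting interaction of finite range is in the same phase as $\omega\otimes\omega'$.
\end{thm}

\begin{proof}
Let $\omega_c=(\omega\otimes\omega')\circ\alpha$, and let $W^1,W^2$ be the strings of Theorem~\ref{thm:model}(iii). Then $\alpha^{-1}(W^j_s\otimes1)$ are strings for $\omega_c$, generated by $\alpha^{-1}(G^j_n(t)\otimes1)$. Their profile does not depend on $m$, and their braiding phase is $\ee(2^{-\ell m-1})\ne1$. For large $m$, Theorem~\ref{thm:commuting} gives the claim.
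\end{proof}

The proof of Theorem~\ref{thm:commuting} is the same in higher dimensions. Decoupled copies of $\omega$ therefore give the same conclusion there.

\subsection{Outline}
Section~\ref{sec:commuting} proves Theorem~\ref{thm:commuting}. Section~\ref{sec:flux} constructs strings by flux insertion and expresses their braiding through a Hall conductance. We construct the rotor model in Section~\ref{sec:rotor} and the spin model in Section~\ref{sec:spin}. Section~\ref{sec:Hall} computes the conductance and finishes the proof of Theorem~\ref{thm:model}. Appendix~\ref{app:gap} proves the gap criterion used in Section~\ref{sec:spin}.

\section{Braiding in commuting models}\label{sec:commuting}

Cutting off the tails of a string produces a small error. Since the phases that we want to exclude are small too, an estimate of this error is not enough. In a commuting model the error can be removed completely by projectors that do not spread. A similar use of commuting projectors, for strictly local operators, appears in \cite{Haah16}.

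\begin{proof}[Proof of Theorem~\ref{thm:commuting}]
Let $r$ be the range. Taking $O=h_v$ in \eqref{eq:gap} shows that $\Omega$ is an eigenvector of $h_v$. Let $\pi_v\in\caA_{B_r(v)}$ be the corresponding eigenprojection, and $\pi_Z=\prod_{v\in Z}\pi_v$ for finite $Z$. If $O$ is local and $Z$ is large, the vector $\pi_ZO\Omega$ is fixed by every $\pi_v$. Then $[H,\pi_ZO]\Omega=0$, and \eqref{eq:gap} gives $\pi_ZO\Omega=\omega(O)\Omega$. By density,
\begin{equation}\label{eq:project}
\lim_{Z\uparrow\bbZ^3}\pi_ZO\Omega=\omega(O)\Omega,\qquad O\in\caA.
\end{equation}

Let $W$ be a string. Put $\tilde G_n=\bbE_{B_{R+|n|/4}(v_n)}G_n$, where $R$ is so large that
$$
\sum_n\sup_t\|\tilde G_n(t)-G_n(t)\|\le\tfrac12 .
$$
This $R$ depends only on the profile. The unitaries $\tilde W_s$ generated by $\tilde G$ are supported in $X=\bigcup_nB_{R+|n|/4}(v_n)$. The unitary $V_s(t)=\tilde W_s(t)W_s(t)^*$ solves
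$$
\partial_tV_s(t)=iV_s(t)\,\Ad W_s(t)\Big(\sum_{|n|\le s}\big(\tilde G_n(t)-G_n(t)\big)\Big).
$$
The generator has norm at most $1/2$ and converges in norm as $s\to\infty$. Hence $V_s(1)$ converges to some $V\in\caA$ with $\|V-1\|\le1/2$. In particular $|\omega(V)|\ge1/2$.

Call a sequence of unit vectors $\psi_s$ \emph{quiet} if $\langle\psi_s,O\psi_s\rangle\to\omega(O)$ for all $O\in\caA$. If $\psi_s$ is quiet, so is $W_s\psi_s$, because $W_s^*OW_s\to\beta^{-1}(O)$ in norm. For a quiet sequence we therefore have
$$
\lim_{s\to\infty}\|\pi_Z\tilde W_s\psi_s-\omega(V)W_s\psi_s\|
=\|(\pi_ZV-\omega(V))\Omega\|=:\epsilon_Z,
$$
and $\epsilon_Z\to0$ by \eqref{eq:project}. Let $Z'$ be the set of $v\in Z$ for which $B_r(v)$ meets $X$. The projectors $\pi_v$ with $v\in Z\setminus Z'$ commute with $\tilde W_s$, and $\pi_v\psi_s-\psi_s\to0$. So the operator $O_{s,Z}=\omega(V)^{-1}\pi_{Z'}\tilde W_s$ satisfies
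\begin{equation}\label{eq:round}
\limsup_{s\to\infty}\|(W_s-O_{s,Z})\psi_s\|\le2\epsilon_Z
\end{equation}
for every quiet sequence. It has norm at most $2$, and it is supported within distance $2r$ of $X$, however large $Z$ is.

We apply this to both strings. A site of $\caL_1$ and a site of $\caL_2$ with indices $n,n'$ have distance $t=\max(|n|,|n'|,m)$, and the radii of their balls add up to at most $2R+t/2$. The two sets $X$ thus have distance at least $m/2-2R$. If $m>4R+8r$, then $O^1_{s,Z}$ and $O^2_{s,Z}$ commute. Using \eqref{eq:round} for the quiet sequences $W^2_s\Omega$ and $\Omega$, we get
$$
\limsup_{s\to\infty}\|W^1_sW^2_s\Omega-O^1_{s,Z}O^2_{s,Z}\Omega\|\le 2\epsilon^1_Z+4\epsilon^2_Z,
$$
and likewise with the indices exchanged. Letting $Z\uparrow\bbZ^3$ gives $\|[W^1_s,W^2_s]\Omega\|\to0$.
\end{proof}

\section{Construction of strings associated with $U(1)$ symmetries}\label{sec:flux}

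This section adapts the construction of \cite{BCFO} to two different charges. Let $\omega$ be a gapped ground state of a bounded interaction of range $1$ on a spin system. Let $q^1_v,q^2_v$ be commuting, uniformly bounded on-site charges with integer spectrum. Assume that $q^1$ is supported in the plane $v_3=m$ and $q^2$ in the plane $v_3=0$. Assume also that each $h_v$ commutes with both total charges.

Let $Q^j=\sum_{v_j\ge0}q^j_v$ be the formal charge of a half-plane, and let $\alpha^j_t=\Ad\ee(tQ^j)$ be the on-site automorphism that it generates. With the filter $\caI$ of \eqref{eq:filter}, set
$$
K^j=\sum_v\caI\big(i[Q^j,h_v]\big).
$$
Only sites within distance $1$ of $\caL_j$ contribute. We group them by their coordinate along the line and write $K^j=\sum_nK^j_n$. Each $K_n^j$ commutes with both total charges. The profile of these terms depends only on the gap and on the norms of $h_v$ and $q^j_v$. The \emph{Hall conductance} between the two charges is the absolutely convergent sum
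\begin{equation}\label{eq:kappa}
\kappa=\sum_{n,n'}\omega\big(i[K^1_n,K^2_{n'}]\big).
\end{equation}

\begin{lem}\label{lem:flux}
The generators $G^j_n(t)=-2\pi\alpha^j_t(K^j_n)$ define strings $W^j$ for $\omega$ along $\caL_j$, and $\theta(W^1,W^2)=\ee(2\pi\kappa)$.
\end{lem}

\begin{proof}
By the gap and the spectral theorem, $\Omega$ is an eigenvector of $q^j_v-\caI(i[q^j_v,H])$. Summing over the half-plane, the derivation $\delta^j=i[Q^j-K^j,\,\cdot\,]$ satisfies $\omega\circ\delta^j=0$ on all operators with finite norms $\|\cdot\|_{0,p}$. Thus the automorphisms $\beta^j_t=\exp(2\pi t\delta^j)$ preserve $\omega$.

Let $\bar Q^j_s$ be the part of $Q^j$ in $B_{2s}(0)$ minus $\sum_{|n|\le s}K^j_n$. Then $\Ad\ee(t\bar Q^j_s)\to\beta^j_t$ pointwise. Since the charge has integer spectrum, passing to the interaction picture gives $\|\ee(\bar Q^j_s)-W^j_s\|=O(s^{-\infty})$. Hence $W^j$ is a string.

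The commutator $[Q^1,K^2_n]$ decays rapidly in $|n|$, because near the site $(n,0,0)$ the charge $Q^1$ agrees either with zero or with the total charge. The same holds with the indices exchanged. So $i[\bar Q^1_s,\bar Q^2_s]$ converges in norm to
$$
J=i[K^1,K^2]-i[Q^1,K^2]-i[K^1,Q^2].
$$
The identities $\omega(\delta^1(K^2_n))=0=\omega(\delta^2(K^1_n))$ show that the three commutators have the same expectation. Hence $\omega(J)=-\kappa$. Moreover $i[J,O]=(\delta^1\delta^2-\delta^2\delta^1)(O)$ has zero expectation for local $O$. As $\omega$ is pure, this implies $J\Omega=-\kappa\Omega$. The same equation holds for the image of $J$ under any automorphism that preserves $\omega$.

Now differentiate $\ee(-t\bar Q^2_s)\ee(-\bar Q^1_s)\ee(t\bar Q^2_s)\ee(\bar Q^1_s)$ in $t$ and let $s\to\infty$. These unitaries converge in norm to the solution of
$$
\partial_tu(t)=-i(2\pi)^2\Big(\int_0^1\beta^2_{-t}\beta^1_{-t'}(J)\,dt'\Big)u(t),\qquad u(0)=1 .
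$$
Therefore $\partial_t\omega(u(t))=i(2\pi)^2\kappa\,\omega(u(t))$, and $\theta(W^1,W^2)=\omega(u(1))=\ee(2\pi\kappa)$.
\end{proof}

\section{Construction of the rotor model}\label{sec:rotor}

We work on the torus $(\bbZ/N)^3$, whose sites we denote by $x$. Blocks of these sites will later become the sites $v$ of the spin model. Constants $c,C>0$ do not depend on $N$ or on the size of the boxes below.

\subsection{A modified exterior derivative}
Let $(S_jf)(x)=f(x+e_j)$ and
$$
\partial_1=S_1-1,\qquad\partial_2=S_2-1,\qquad\partial_3=S_3-2 .
$$
The coefficient $2$ is the only difference from ordinary lattice electrodynamics. A $k$-form is a function on the $k$-cells of the cubic lattice, each labelled by its base point and its directions. We set
$$
(d\lambda)_j=\partial_j\lambda,\qquad(da)_{ij}=\partial_ia_j-\partial_ja_i,\qquad dF=\partial_1F_{23}-\partial_2F_{13}+\partial_3F_{12}.
$$
Then $d^2=0$. Norms, scalar products and the transpose $d^T$ refer to $l^2$. A \emph{box} $X$ is a product of three closed intervals with integer ends. Let $C(X)$ be the forms on the cells of $X$. Let $C_0(X)$ be those that vanish on the cells contained in $\partial X$. We extend forms by zero when needed.

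\begin{lem}\label{lem:exact}
\begin{enumerate}
\item[(i)] Over $\bbZ$ and over $\bbR$, the complex $(C_0(X),d)$ is exact in degrees $0,1,2$, while $(C(X),d)$ and $(C(X),d^T)$ are exact in degrees $1,2,3$. The nonzero singular values of these maps are at least $c/\diam X$.
\item[(ii)] On the torus, $dd^T+d^Td$ acts on each component as $\Delta=\sum_j\partial_j^T\partial_j$, and $1\le\Delta\le17$. The real complex is exact. The second integer cohomology group has $(2^N-1)^2$ elements.
\end{enumerate}
\end{lem}

\begin{proof}
Each complex is a tensor product of three complexes with two terms. On an interval, $\partial_j$ is split injective with cokernel $\bbZ$ in the case of $C_0$, and it is surjective with kernel $\bbZ$ in the case of $C$. Both facts hold because $S_j$ has coefficient $1$. The K\"unneth formula gives exactness. The Hodge Laplacian of a tensor product is the sum of those of the factors. Their nonzero eigenvalues are at least $c/(\diam X)^2$ for $j=1,2$ and at least $1$ for $j=3$.

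On the torus the $\partial_j$ are commuting normal operators with $\|\partial_1\|,\|\partial_2\|\le2$ and $1\le\partial_3^T\partial_3\le9$. Over $\bbZ$, the map $\partial_3$ on the circle is injective with cokernel $\bbZ/(2^N-1)$. The planar complex has cohomology $\bbZ,\bbZ^2,\bbZ$. So the second cohomology group is $(\bbZ/(2^N-1))^2$.
\end{proof}

\subsection{Hilbert space and charges}
The configuration space is the abelian Lie group
$$
\Xi=\{(A,F):\ A\text{ an $\bbR/\bbZ$-valued $1$-form},\ F\text{ a real $2$-form},\ F\equiv dA \bmod \bbZ\}.
$$
Let $\caH=L^2(\Xi)$. For a real $1$-form $a$ put $(T_a\psi)(A,F)=\psi(A+a,F+da)$.

Let $\hat A$ be the lift of $A$ with values in $[0,1)$. To the site $x$ we assign the three angles $A_j(x)$ and the values at $x$ of the three integers
\begin{equation}\label{eq:coordinates}
n_{12}=F_{12}-(d\hat A)_{12},\qquad n_{13}=\lfloor F_{13}\rfloor,\qquad n_{23}=\lfloor F_{23}\rfloor .
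\end{equation}
These are free coordinates on $\Xi$, in which Haar measure is a product measure. Hence $\caH=\bigotimes_xL^2((\bbR/\bbZ)^3\times\bbZ^3)$.

The value of $F$ on a face depends only on coordinates within distance $1$. If $a$ is supported on one edge, then $T_a$ rotates the angle of that edge. It also shifts the integers of the adjacent faces, by amounts that depend on nearby angles. So $T_a$ and functions of $F$ are local operators, supported within distance $2$ of the cells involved.

The electric and magnetic charges at $x$ are $(2\pi i)^{-1}\partial/\partial A_3(x)$ and $n_{12}(x)$. They commute and have integer spectrum. We call an operator \emph{neutral} if it commutes with the sum of either charge over each plane $x_3=\text{const}$. All $T_a$ and all functions of $F$ are neutral. Indeed, a common rotation of the angles $A_3$ in one plane is a translation of $\Xi$ that fixes $F$. The sum of $n_{12}$ over a plane equals that of $F_{12}$, which $T_a$ does not change.

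\subsection{Ground states}
Let $X$ be a box or the whole torus. In the second case $C_0(X)$ means all forms. Let $V_X$ be the space of real $2$-forms $da$ with $a\in C_0(X)$, and let $p_X$ be the orthogonal projection onto it.

Let $\Sigma_X$ be the projection onto the vectors that satisfy two constraints. They are supported where $dF=0$ on all unit cubes of $X$, and they are fixed by $T_{d\lambda}$ for all $0$-forms $\lambda\in C_0(X)$. The projection $\Sigma_X$ commutes with all $T_a$ and all functions of $F$.

On $\Ran\Sigma_X$, the operator $T_a$ with $a\in C_0(X)$ depends only on $da$, by Lemma~\ref{lem:exact}. These operators translate $p_XF$. The Stone--von Neumann theorem thus identifies $\Ran\Sigma_X$ with the tensor product of $L^2(V_X)$ and a multiplicity space. We let $\Pi_X\le\Sigma_X$ be the projection onto the Gaussian $e^{-\|p_XF\|^2/2}$ in the first factor. It decreases as $X$ grows.

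For the whole torus we denote this projection by $P$. Its range has one vector for each orbit of the translations $(a,da)$ on $\{dF=0\}$. The orbits are labelled by the integer cohomology class of $F-d\hat A$. So $P$ has rank
$$
D=(2^N-1)^2 .
$$
In every state in $\Ran P$, the form $F$ is a centred Gaussian with covariance at most $1/2$.

\begin{lem}\label{lem:merge}
Let $X_i\subset X$ be boxes. Suppose that each unit cube of $X$ lies in some $X_i$, and that each interior vertex of $X$ is interior to some $X_i$. Suppose also that each $f\in V_X$ is a sum of $f_i\in V_{X_i}$ with $\sum_i\|f_i\|^2\le C_1\|f\|^2$. Then
$$
1-\Pi_X\le(1+C_1)\sum_i(1-\Pi_{X_i}).
$$
\end{lem}

\begin{proof}
We have $\Sigma_X=\prod_i\Sigma_{X_i}$, so $1-\Sigma_X\le\sum_i(1-\Pi_{X_i})$. Next, $\|f\|^2=\sum_i\langle f_i,p_{X_i}f\rangle$ and the Cauchy--Schwarz inequality give $\sum_ip_{X_i}\ge C_1^{-1}$ on $V_X$. Identify $L^2(V_X)$ with the Fock space over $V_X$. On the $n$-particle space, $\Pi_{X_i}$ acts as $(1-p_{X_i})^{\otimes n}$, and for $n\ge1$
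$$
\sum_i\big(1-(1-p_{X_i})^{\otimes n}\big)\ge\sum_ip_{X_i}\otimes1\otimes\dots\otimes1\ge C_1^{-1}.
$$
Hence $\Sigma_X-\Pi_X\le C_1\sum_i(1-\Pi_{X_i})$. Adding the two bounds proves the lemma.
\end{proof}

\subsection{Local tests}
The projection $\Pi_X$ does not determine the state in the middle of $X$, because a large field at the boundary reaches the middle through an exponential tail. We add a cutoff to prevent this. Let $X(x,r)=x+[-r,r]^3$, where $r\le N/10$ is a large multiple of $4$. For $X=X(x,r)$ put
$$
\eta=1_XF-p_XF,\qquad \Theta(x,r)=\Pi_X\,\mathbf 1(\|\eta\|\le r^3).
$$
The form $\eta$ is unchanged by $T_a$ for $a\in C_0(X)$. So it commutes with $\Pi_X$, and $\Theta(x,r)$ is a projection. It is real, neutral, supported within distance $2$ of $X$, and independent of $N$.

We will repeatedly use an elementary observation. Let $\Theta$ and $P\ne0$ be projections with $\|(1-\Theta)P\|\le\epsilon\le1/2$. Suppose that $\dist(\Theta O\Theta,\bbC\Theta)\le\epsilon\|O\|$ for all $O$ in some $*$-algebra. Then for such $O$,
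\begin{equation}\label{eq:transfer}
\dist(POP,\bbC P)\le C\epsilon\|O\|,\qquad\|O\Theta\|\le\|OP\|+C\sqrt\epsilon\,\|O\| .
\end{equation}
The first bound holds with the same scalar as for $\Theta$. The second follows by applying this to $O^*O$.

\begin{lem}\label{lem:tests}
Write $\Theta=\Theta(x,r)$.
\begin{enumerate}
\item[(i)] $\|(1-\Theta)P\|\le Ce^{-cr}$.
\item[(ii)] If $O$ is supported within distance $2r/3$ of $x$, then $\dist(\Theta O\Theta,\bbC\Theta)\le Ce^{-cr}\|O\|$.
\item[(iii)] Let $r\le r'\le400r$, and let at most $10^9$ boxes $X(x_i,r/2)$ cover $X(x,r')$. Then for all $\psi$,
$$
\|(1-\Theta(x,r'))\psi\|\le C\sum_i\|(1-\Theta(x_i,r))\psi\|+Ce^{-cr}\|\psi\| .
$$
\item[(iv)] If any number of boxes $X(x_i,r/2)$ cover the torus, then $1-P\le18\sum_i(1-\Pi_{X(x_i,r)})$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $P\le\Pi_X$ and $\|\eta\|\le\|1_XF\|$. The cutoff can fail only if $|F|>r$ on some face of $X$. In $\Ran P$ this has probability at most $Cr^3e^{-r^2}$.

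(ii) Let $Y=X(x,3r/4)$. On $\Ran\Pi_X$ we have $d\eta=0$ on the cubes of $X$ and $d^T\eta=0$ on its interior edges. So $\Delta\eta=0$ at distance $2$ or more from $\partial X$, and $\eta=(1-\Delta/17)^n\eta$ on $Y$ for $n\le r/4-3$. Since $\|1-\Delta/17\|\le16/17$,
\begin{equation}\label{eq:eta}
\|\eta|_Y\|\le Ce^{-cr}\quad\text{on }\Ran\Theta .
\end{equation}

Consider operators $M$ that are products of two factors. The first is the translation by an element $(A',F')\in\Xi$ supported on the interior cells of $Y$. The second is a character $\ee(\langle u,A\rangle+\langle f,F\rangle)$, where $u,f\in C(Y)$ and $u$ is integer. Such operators span a $*$-algebra. Its weak closure contains the functions of the coordinates \eqref{eq:coordinates} and of the angles, the shifts of the integers, and therefore the rotations of the angles, at all sites within $2r/3$ of $x$. So it contains every operator supported there. By the Kaplansky density theorem it suffices to treat a finite linear combination $O$ of the $M$.

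The constraints give $\Pi_XM\Pi_X=0$ unless $dF'=0$ and $d^Tu=0$. Suppose that both hold. Lemma~\ref{lem:exact} gives $F'-d\hat A'=dz$ with an integer $z\in C_0(Y)$, so the translation is $T_{\hat A'+z}$. It also gives $u=d^Tf'$ with an integer $f'\in C(Y)$, so the character is $\ee(\langle f+f',F\rangle)$. Writing $F=p_XF+\eta$ on $Y$, we find that $\Pi_XM\Pi_X$ is a constant times $\ee(\langle f+f',\eta\rangle)\Pi_X$. Hence
$$
\Pi_XO\Pi_X=\phi_O(\eta|_Y)\,\Pi_X
$$
with a continuous function $\phi_O$. For $a\in C_0(X)$, the same formula for $T_aOT_a^*$ holds with the function $\phi_O(\,\cdot+da|_Y)$.

Translating a Gaussian gives $\|(T_a-1)\Pi_X\|\le\|da\|$. So for every point $\xi$ in the joint spectrum of $\eta|_Y$ on $\Ran\Pi_X$,
$$
|\phi_O(\xi+da|_Y)-\phi_O(\xi)|\le2\|da\|\,\|O\| .
$$
The form $\xi$ is closed on $Y$. By Lemma~\ref{lem:exact} we can choose $a\in C(Y)$ with $da|_Y=-\xi$ and $\|da\|\le Cr\|\xi\|$. With \eqref{eq:eta}, this yields $\|\Theta O\Theta-\phi_O(0)\Theta\|\le Ce^{-cr}\|O\|$.

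(iii) Let $X'=X(x,r')$ and $X_i=X'\cap X(x_i,r)$. Choose a partition of unity $\chi_i$ on $X'$ with gradients at most $C/r$, such that $\chi_i$ is supported in $X(x_i,3r/4)$. Any $f\in V_{X'}$ equals $da$ with $a\in C_0(X')$ and $\|a\|\le Cr\|f\|$. The forms $f_i=d(\chi_ia)\in V_{X_i}$ sum to $f$, and
$$
\|f_i\|\le\|f\|+Cr^{-1}\|a\|\le C\|f\| .
$$
By Lemma~\ref{lem:merge}, $\|(1-\Pi_{X'})\psi\|\le C\sum_i\|(1-\Theta(x_i,r))\psi\|$.

It remains to treat the cutoff. Let $E_i$ be the indicator that $|F|>r'$ on some face based in $X(x_i,r/2)$. The indicator that the cutoff in $\Theta(x,r')$ fails is at most $\sum_iE_i$. As in (i), $\|E_iP\|\le Ce^{-cr}$. By (i), (ii) and \eqref{eq:transfer}, also $\|E_i\Theta(x_i,r)\|\le Ce^{-cr}$. Thus $\|E_i\psi\|\le\|(1-\Theta(x_i,r))\psi\|+Ce^{-cr}\|\psi\|$.

(iv) An exact $2$-form $f$ on the torus equals $da$ with $a=d^T\Delta^{-1}f$, and $\|a\|\le\|f\|$. Split $a$ into pieces $a_i$ with disjoint supports, with $a_i$ based in $X(x_i,r/2)$. Then $\sum_i\|da_i\|^2\le17\|f\|^2$, and Lemma~\ref{lem:merge} applies.
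\end{proof}

\section{Construction of the spin model}\label{sec:spin}

\subsection{A criterion for a gap}
Consider a torus $\Lambda=(\bbZ/L)^3$ with arbitrary separable Hilbert spaces at its sites. Put $\rho_j=100^j$, and let $j_*$ be the largest $j$ with $\rho_j\le L/100$.

\begin{defn}\label{def:tests}
A \emph{system of tests} with constants $(C_0,\varepsilon)$ consists of a projection $P$ of finite rank $D\ge1$ and projections $\Gamma_{v,j}\in\caA_{B_{\rho_j}(v)}$, $0\le j\le j_*$. With $\varepsilon_j=\varepsilon e^{-\rho_j}$ and $\Gamma_{v,j_*+1}=P$, we require the following.
\begin{enumerate}
\item[(T0)] There are projections $\Pi_v\in\caA_{B_1(v)}$ with $\Pi_vP=P$ and $1-P\le C_0\sum_v(1-\Pi_v)$.
\item[(T1)] $\|(1-\Gamma_{v,j})P\|\le\varepsilon_j$ for $0\le j\le j_*$.
\item[(T2)] $\dist(\Gamma_{v,j}O\Gamma_{v,j},\bbC\Gamma_{v,j})\le\varepsilon_j\|O\|$ for $1\le j\le j_*$ and $O\in\caA_{B_{\rho_j/10}(v)}$.
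\item[(T3)] For $1\le j\le j_*+1$ there is a set $N_j$ of at most $C_0$ lattice vectors, contained in $B_{4\rho_j}(0)$ if $j\le j_*$, such that for all $v$ and $\psi$,
$$
\|(1-\Gamma_{v,j})\psi\|\le C_0\sum_{u\in N_j}\|(1-\Gamma_{v+u,j-1})\psi\|+\varepsilon_{j-1}\|\psi\| .
$$
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:gap}
For every $C_0\ge1$ there are $\varepsilon,g>0$ and $L_0$ with the following property. Take a system of tests with constants $(C_0,\varepsilon)$ and $L\ge L_0$. Let $V_v$ be self-adjoint with $\|V_v\|+\sup_re^r\dist(V_v,\caA_{B_r(v)})\le\varepsilon$, and set
$$
H=\sum_v(1-\Gamma_{v,0}+V_v).
$$
\begin{enumerate}
\item[(i)] The bottom of the spectrum of $H$ consists of $D$ eigenvalues in an interval of length $O(L^{-\infty})$, followed by a gap of at least $g$. Their spectral projection $P_H$ is joined to $P$ by a path of projections that depends norm continuously on $P$, the $\Gamma_{v,j}$ and the $V_v$.
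\item[(ii)] Let $\omega_L=D^{-1}\Tr(P_H\,\cdot\,)$. For $O\in\caA_{B_r(0)}$ with $r$ fixed,
$$
\|P_HOP_H-\omega_L(O)P_H\|=O(L^{-\infty})\|O\| .
$$
\item[(iii)] Suppose that two such systems with $V=0$, on tori of side at least $R$, have the same $\Gamma_{v,j}$ whenever $v\in B_{R/10}(0)$ and $\rho_j\le R/100$. Then their values of $\omega_L(O)$ differ by $O(R^{-\infty})\|O\|$.
\end{enumerate}
No constant depends on $D$ or on the Hilbert spaces at the sites.
\end{prop}

The proof is in Appendix~\ref{app:gap}.

\subsection{Tests of finite rank}
Let $\ell$ be a large multiple of $4$ and $N=\ell L$. We regard the block $\ell v+[0,\ell)^3$ as a single site $v\in\Lambda$, and we let $x_v=\ell v+\frac\ell2(1,1,1)$. Fix $v$ and $j$, and put
$$
r=\ell\rho_j,\qquad\Theta=\Theta(x_v,r),\qquad\Theta^+=\Theta(x_v,4r).
$$
For an integer $M$, let $\sfR$ be the product projection on the blocks in $B_{\rho_j}(v)$ that restricts all integer coordinates, and all Fourier modes of the angles, to $[-M,M]$. It has finite rank, is real, and commutes with the on-site charges. As $M\to\infty$ it tends strongly to $1$.

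By Lemma~\ref{lem:tests}(ii), $\Theta^+(1-\sfR)\Theta^+$ is within $Ce^{-cr}$ of a multiple of $\Theta^+$, for every $M$. Evaluating on one fixed unit vector in $\Ran\Theta^+$, we find $M=M(r)$ with $\|(1-\sfR)\Theta^+\|\le Ce^{-cr}$. By Lemma~\ref{lem:tests}(i) and \eqref{eq:transfer}, $\|(1-\Theta)\Theta^+\|\le Ce^{-cr}$ as well. Hence
$$
\|(1-\Theta\sfR)\Theta^+\|\le\tau^2
$$
for some $\tau=Ce^{-cr}$, which is less than $1$ when $\ell$ is large.

We define $\Gamma_{v,j}$ as the spectral projection of $\sfR\Theta\sfR$ for the interval $[1-\tau,1]$. It is real, neutral, independent of $L$, and $\Gamma_{v,j}\le\sfR$. Unit vectors in its range satisfy $\langle\psi,\Theta\psi\rangle\ge1-\tau$. Unit vectors in $\Ran\Theta^+$ satisfy $\langle\psi,\sfR\Theta\sfR\psi\rangle\ge1-2\tau^2$. Since $\tau(1-\Gamma_{v,j})\le1-\sfR\Theta\sfR$, we obtain
\begin{equation}\label{eq:sandwich}
\|(1-\Theta)\Gamma_{v,j}\|^2\le\tau,\qquad\|(1-\Gamma_{v,j})\Theta^+\|^2\le2\tau .
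\end{equation}

These projections form a system of tests. Property (T0) is Lemma~\ref{lem:tests}(iv) with $r=\ell$. Properties (T1) and (T2) follow from parts (i) and (ii) of that lemma and \eqref{eq:sandwich}. For (T3) with $j\le j_*$, take $N_j=\rho_{j-1}\bbZ^3\cap B_{4\rho_j}(0)$. Pass from $\Gamma_{v,j}$ to $\Theta^+$ by the second bound in \eqref{eq:sandwich}, apply part (iii), and return to the $\Gamma_{v+u,j-1}$ by the first bound. For $j=j_*+1$ use part (iv). A bounded number of boxes suffices there because $L<10^4\rho_{j_*}$.

The constant $C_0$ does not depend on $\ell$, and the errors at scale $j$ are at most $Ce^{-c\ell\rho_j}$. We now fix $\ell$ so large that Proposition~\ref{prop:gap} applies.

\begin{proof}[Proof of Theorem~\ref{thm:model}(i) and (ii)]
Let $\sfR_v$ be the cutoff with $M=M(\ell)$ on the single block $v$. The spin at $v$ is the finite dimensional space $\Ran\sfR_v$, and
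$$
h_v=1-\Gamma_{v,0}.
$$
This interaction is translation invariant, real, and of range $1$. A perturbation of the spin system is extended by zero to the rotors on its support.

On $\caH$, the Hamiltonian commutes with every $\sfR_w$. On the subspace $\sfR_w=0$ it acts trivially on the infinite dimensional factor at $w$, so no spectral projection has finite nonzero rank there. Hence $P_H\le\sfR_w$ for all $w$. Part (i) now follows from Proposition~\ref{prop:gap}(i).

By parts (ii) and (iii) of the proposition, all unit vectors $\psi_L\in\Ran P_H$ have one limit state $\omega$, which is translation invariant. If $\psi_L$ is a lowest eigenvector and $O$ is local, then
$$
\langle\psi_L,O^*[H,O]\psi_L\rangle\ge g\big(\|O\psi_L\|^2-\|P_HO\psi_L\|^2\big).
$$
Since $\|P_HO\psi_L\|\to|\omega(O)|$, we obtain \eqref{eq:gap}.
\end{proof}

\section{Computation of Hall conductance}\label{sec:Hall}

Fix $m\ge0$. Let $q^1_v$ be the electric charge of the part of the block $v$ that lies in the plane $x_3=\ell m$. Let $q^2_v$ be the magnetic charge of the part that lies in the plane $x_3=0$. On the spin system these satisfy the assumptions of Section~\ref{sec:flux}, with bounds independent of $m$. By Lemma~\ref{lem:flux}, Theorem~\ref{thm:model}(iii) follows from the next statement.

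\begin{prop}\label{prop:kappa}
$2\pi\kappa=2^{-\ell m-1}$.
\end{prop}

As in \cite{AvronSeiler,HM,QHE1}, we obtain $\kappa$ from a Chern number. For a smooth family of finite rank projections $P^\varphi$ over $\varphi\in\bbR^2/\bbZ^2$, this number is
$$
\mathrm{Ch}=\frac1{2\pi i}\int\Tr\big(P^\varphi[\partial_{\varphi_1}P^\varphi,\partial_{\varphi_2}P^\varphi]\big)\,d^2\varphi .
$$
It extends to norm continuous families as a homotopy invariant.

\begin{proof}
\emph{Twisted boundary conditions.} Let $O$ be neutral and supported in a box of side less than $N$. Lift the box to $\bbZ^3$ and let $O^\varphi$ be the conjugate of $O$ by the on-site unitary
\begin{equation}\label{eq:twist}
\ee\Big(\sum_v\varphi_1\lfloor v_1/L\rfloor q^1_v+\varphi_2\lfloor v_2/L\rfloor q^2_v\Big),
\end{equation}
where the sum runs over the blocks that meet the box. The result does not depend on the box or on the lift, and it is periodic in $\varphi$. For the tests $\Gamma_{v,j}$ it is smooth in $\varphi$, since they lie below a cutoff $\sfR$.

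We describe the twisted rotor model explicitly. Let $\sigma$ be the $2$-form with $\sigma_{13}=1$ on $\{x_1=-1,\ x_3=\ell m\}$ and zero elsewhere. Let $\gamma$ be the $1$-form with $\gamma_1=1$ on $\{x_2=x_3=0\}$ and zero elsewhere. Consider functions $\psi(A,F)$ of a real $1$-form $A$ and a real $2$-form $F\equiv dA+\varphi_1\sigma \bmod\bbZ$, subject to
\begin{equation}\label{eq:bc}
\psi(A+u,F)=\ee(-\varphi_2\langle\gamma,u\rangle)\,\psi(A,F)\quad\text{for integer }u .
\end{equation}
Restricting to $A=\hat A$ and using the coordinates \eqref{eq:coordinates}, we identify this space with $\caH$.

Under this identification, the twists of $T_a$ and of functions of $F$ are given by their original formulas. Indeed, the electric part of \eqref{eq:twist} adds $\varphi_1\lfloor x_1/N\rfloor$ to $A_3$ in the plane $x_3=\ell m$, which adds $\varphi_1\sigma$ to $dA$. For the magnetic part, note that $T_a$ shifts $n_{12}$ by $(du)_{12}$, where $u=\lfloor\hat A+a\rfloor$. Summation by parts gives
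$$
\sum_{x_3=0}\lfloor x_2/N\rfloor(du)_{12}(x)=\langle\gamma,u\rangle,
$$
so the conjugation produces the phase in \eqref{eq:bc}.

\emph{The Chern number of the rotor model.} On the torus $\partial_3^{-1}=-\sum_{n\ge0}2^{-n-1}S_3^n$. Define a $1$-form $b$ by $b_1=-\partial_3^{-1}\sigma_{13}$ and $b_2=b_3=0$. Then $db=\sigma$, and for $N>\ell m$
$$
\nu_N:=\langle\gamma,b\rangle=\frac{2^{-\ell m-1}}{1-2^{-N}} .
$$
Since $d^T\gamma=0$, there is a real $2$-form $f$ with $d^Tf=\gamma$. The formula
$$
(U_\varphi\psi)(A,F)=\ee\big(-\varphi_2(\langle\gamma,A\rangle-\langle f,F\rangle)\big)\,\psi(A+\varphi_1b,F)
$$
defines a unitary from the untwisted space to the twisted one. As a family on $\caH$ it is strongly continuous. It intertwines each $T_a$ and each function of $F$ with its twist, and hence does the same for the projections $\Pi_X$ and $\Theta(x,r)$. In particular $U_{e_1}$ and $U_{e_2}$ commute with $P$. Direct substitution gives
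$$
U_{\varphi+e_1}=U_\varphi U_{e_1},\qquad U_{\varphi+e_2}=\ee(\nu_N\varphi_1)\,U_\varphi U_{e_2}.
$$
So $P^\varphi=U_\varphi PU_\varphi^*$ is periodic, and it is norm continuous because it has finite rank.

Applying $U_\varphi$ to a basis of $\Ran P$ gives a continuous unit section $\Psi$ of the determinant line bundle over $\bbR^2$. Up to constant phases, it satisfies $\Psi(\varphi+e_1)=\Psi(\varphi)$ and $\Psi(\varphi+e_2)=\ee(D\nu_N\varphi_1)\Psi(\varphi)$. These transition functions give $\mathrm{Ch}=-D\nu_N$.

\emph{The Chern number of the spin model.} The projections $P^\varphi$ and $\Gamma^\varphi_{v,j}$ form a system of tests with the same constants as before. To see this, note that parts (i), (iii) and (iv) of Lemma~\ref{lem:tests} are preserved by conjugation with $U_\varphi$. Part (ii) and \eqref{eq:sandwich} are preserved by conjugation with \eqref{eq:twist}. Let $P_H^\varphi$ be the low energy projection of $H^\varphi=\sum_vh^\varphi_v$. It lies in the spin space, as in Section~\ref{sec:spin}. By Proposition~\ref{prop:gap}(i), the family $P_H^\varphi$ is homotopic to $P^\varphi$. So its Chern number is also $-D\nu_N$.

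Let $\mathcal K_j=\caI(\partial_{\varphi_j}H^\varphi)$, with the filter taken for $H^\varphi$. Then $\partial_{\varphi_j}P_H^\varphi=i[\mathcal K_j,P_H^\varphi]$, and cyclicity of the trace gives
$$
\Tr\big(P^\varphi_H[\partial_{\varphi_1}P^\varphi_H,\partial_{\varphi_2}P^\varphi_H]\big)=\Tr\big(P_H^\varphi[\mathcal K_1,\mathcal K_2]\big).
$$
The operator $\mathcal K_j$ is a sum of terms localized along $\caL_j$, so the commutator is localized near the origin, uniformly in $L$. In $B_{L/4}(0)$ the twisted tests are the conjugates of the untwisted ones by $\ee(\varphi_1Q^1+\varphi_2Q^2)$. Up to an error $O(L^{-\infty})$, the commutator is the conjugate of $(2\pi)^2[K^1,K^2]$ by the same on-site unitary. Proposition~\ref{prop:gap}(iii) therefore shows that, uniformly in $\varphi$,
$$
D^{-1}\Tr\big(P_H^\varphi[\mathcal K_1,\mathcal K_2]\big)\longrightarrow-i(2\pi)^2\kappa\qquad(L\to\infty).
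$$
Integrating over $\varphi$, we get $\nu_N\to2\pi\kappa$.
\end{proof}

\appendix

\section{Locality estimates}\label{app:locality}

We say that a family has \emph{size} $\eta$ if it has profile $(C_p\eta)$, where the $C_p$ depend only on quantities that have been fixed. The following consequences of the Lieb--Robinson bound are standard, see \cite{NSY,KS22}. They hold on $\bbZ^3$ and on tori, with constants independent of the volume and of the Hilbert spaces at the sites.

\subsection{Time evolution}
If $(G_w)$ and $(O_v)$ have sizes $\eta'$ and $\eta$, then $(\sum_w[G_w,O_v])_v$ has size $\eta\eta'$. A norm continuous, self-adjoint family $G_w(t)$ of size $1$ generates automorphisms. These and their inverses are the pointwise limits of the evolutions generated by finite partial sums. For bounded times they map families of size $\eta$ to families of size $\eta$. If the $G_w$ have exponentially decaying tails, the constants grow at most polynomially in $|t|$.

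Duhamel's formula gives two comparisons. Changing the generator by a family of size $\eta'$ changes the evolution of $O_v$ by a family of size $\eta\eta'$. If the terms of two generators differ by $O(R^{-\infty})$ in $B_R(v)$, then the two evolutions of $O_v$ differ by $O(R^{-\infty})\eta$.

\subsection{Filters and spectral flow}
Given $g>0$, there is a real odd function $w_1$, integrable against every polynomial, with $\int w_1(t)e^{iEt}dt=i/E$ for $|E|\ge g$. Let $w_0$ be a real even Schwartz function with integral $1$ whose Fourier transform is supported in $(-g,g)$. For a Hamiltonian with exponentially decaying tails and dynamics $\tau_t$, put
\begin{equation}\label{eq:filter}
\caI(O)=\int w_1(t)\tau_t(O)\,dt,\qquad\caJ(O)=\int w_0(t)\tau_t(O)\,dt .
\end{equation}
Both maps preserve sizes and obey the two comparisons above.

On a torus, suppose that the spectral projection $P_s$ of a smooth path $H_s$ is separated from the rest of the spectrum by at least $g$. Then $\caJ_s(O)$ commutes with $P_s$, and $\caJ_s(H_s)=H_s$. Moreover $\partial_sP_s=i[\caI_s(\partial_sH_s),P_s]$ \cite{BMNS,NSY}. The unitary generated by $\caI_s(\partial_sH_s)$ is the spectral flow.

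\section{A spectral gap from local tests}\label{app:gap}

Here we prove Proposition~\ref{prop:gap}. We first correct the tests so that they annihilate $P$ exactly, and we show that the resulting Hamiltonian dominates every local perturbation that annihilates $P$. The last step is the continuity argument of \cite{BH,MZ}. Constants depend only on $C_0$, and $\varepsilon$ is small.

Put $\delta_j=\sqrt{\varepsilon_j}$. By (T1), (T2) and \eqref{eq:transfer},
\begin{equation}\label{eq:T2'}
\|O\Gamma_{v,j}\|\le\|OP\|+C\delta_j\|O\|,\qquad O\in\caA_{B_{\rho_j/10}(v)},\quad1\le j\le j_* .
\end{equation}
For $0\le j\le j_*$ define
$$
a_{v,j}=(1-\Gamma_{v,j})(1-\Gamma_{v,j+1})\cdots(1-\Gamma_{v,j_*})(1-P),
$$
and let $a_{v,j}=1-P$ for $j>j_*$. Then $a_{v,j}P=0$ and $a_{v,j}=(1-\Gamma_{v,j})a_{v,j+1}$ for $j\le j_*+1$. Telescoping gives
\begin{equation}\label{eq:telescope}
1-P=a_{v,j}+\sum_{i=j}^{j_*}\Gamma_{v,i}\,a_{v,i+1}.
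\end{equation}

For $j\le i\le j_*$, the partial product $t_{v,j,i}=(1-\Gamma_{v,j})\cdots(1-\Gamma_{v,i})$ is supported in $B_{\rho_i}(v)$, and $\|t_{v,j,i}P\|\le\delta_i$ by (T1). Hence $\|t_{v,j,i}\Gamma_{v,i+1}\|\le C\delta_i$ by \eqref{eq:T2'}. Summing these bounds over the scales from $i$ on,
\begin{equation}\label{eq:tails}
\|a_{v,j}-t_{v,j,i}\|\le C\delta_i .
\end{equation}
We set
$$
H_0=\sum_va_{v,0}^*a_{v,0}.
$$
By \eqref{eq:tails}, $H-H_0$ is a sum of terms of size $\sqrt\varepsilon$ with exponentially decaying tails.

\begin{lem}\label{lem:scales}
For a vector $\psi$ let $A_j=(\sum_v\|a_{v,j}\psi\|^2)^{1/2}$, and let $\mu=2C_0^2$. Then $A_j\le\mu^jA_0$ for all $j$, and $A_0^2=\langle\psi,H_0\psi\rangle$.
\end{lem}

\begin{proof}
Let $1\le j\le j_*+1$. Apply (T3) to $a_{v,j+1}\psi$, and use \eqref{eq:tails} to replace $1-\Gamma_{w,j-1}$ by $a_{w,j-1}$. This gives
$$
\|a_{v,j}\psi\|\le C_0\sum_{w\in v+N_j}\|a_{w,j-1}a_{v,j+1}\psi\|+C\delta_{j-1}\|a_{v,j+1}\psi\| .
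$$
By \eqref{eq:telescope},
$$
a_{w,j-1}a_{v,j+1}=a_{w,j-1}-\sum_{i=j+1}^{j_*}a_{w,j-1}\Gamma_{v,i}\,a_{v,i+1}.
$$
For $i$ in this range, $t_{w,j-1,i-1}$ is supported in $B_{5\rho_{i-1}}(v)\subset B_{\rho_i/10}(v)$. So \eqref{eq:T2'} and \eqref{eq:tails} give $\|a_{w,j-1}\Gamma_{v,i}\|\le C\delta_{i-1}$. Taking the $l^2$ norm in $v$, we obtain
$$
A_j\le C_0^2A_{j-1}+C\sum_{i=j}^{j_*+1}\delta_{i-1}A_{i+1}.
$$
Let $M=\max_j\mu^{-j}A_j$, which is attained at some $j\le j_*+1$. For $1\le j\le j_*+1$ and small $\varepsilon$,
$$
\mu^{-j}A_j\le\frac M2+CM\sum_{i\ge1}\delta_{i-1}\mu^{i}\le\frac34M .
$$
So the maximum is attained at $j=0$.
\end{proof}

\begin{lem}\label{lem:relative}
Let $(Y_v)$ have size $\eta$ and $Y_vP=0$. Then $\sum_vY_v^*Y_v\le C\eta^2H_0$. If the $Y_v$ are self-adjoint, then also $\pm\sum_vY_v\le C\eta H_0$.
\end{lem}

\begin{proof}
Approximating $Y_v$ in $B_{\rho_i/10}(v)$ and using \eqref{eq:T2'}, we find $\|Y_v\Gamma_{v,i}\|\le C_p\eta\rho_i^{-p}$ for every $p$. Put $\Gamma_{v,-1}=1$ and $\rho_{-1}=1$, so that \eqref{eq:telescope} reads $1-P=\sum_{i\ge-1}\Gamma_{v,i}a_{v,i+1}$. Inserting this to the right of $Y_v$ gives
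$$
\Big(\sum_v\|Y_v\psi\|^2\Big)^{1/2}\le C_p\eta\sum_i\rho_i^{-p}A_{i+1}.
$$
For $100^p>\mu$ this is at most $C\eta A_0$, by Lemma~\ref{lem:scales}.

In the self-adjoint case we insert the same identity on both sides. The norm of $\Gamma_{v,i}Y_v\Gamma_{v,i'}$ is at most the smaller of $\|Y_v\Gamma_{v,i}\|$ and $\|Y_v\Gamma_{v,i'}\|$, hence at most $C_{2p}\eta(\rho_i\rho_{i'})^{-p}$. Therefore
$$
\sum_v|\langle\psi,Y_v\psi\rangle|\le C\eta\Big(\sum_i\rho_i^{-p}A_{i+1}\Big)^2\le C\eta A_0^2 .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Lemma~\ref{lem:relative} with $Y_v=1-\Pi_v$ and (T0) give $H_0\ge2g(1-P)$ for some $g>0$ that depends only on $C_0$. Also $H_0P=0$.

Let $H_s=H_0+s(H-H_0)$, with local terms $h_v(s)$. Its min-max values $\lambda_1(s)\le\lambda_2(s)\le\dots$ are continuous in $s$. Suppose that $\lambda_{D+1}-\lambda_D\ge g$ on $[0,s]$. The spectral flow $U$ then maps $P$ to the projection $UPU^*$ onto the lowest $D$ eigenvalues of $H_s$. Its generator has size $\sqrt\varepsilon$. We have
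$$
U^*H_sU=H_0+\sum_vX_v,\qquad X_v=U^*\caJ_s(h_v(s))U-\caJ_0(h_v(0)).
$$
By Appendix~\ref{app:locality}, the $X_v$ are self-adjoint, commute with $P$, and have size $\sqrt\varepsilon$.

Approximate $X_v$ in $B_{\rho_{j_*}/10}(v)$ and use the first bound in \eqref{eq:transfer}. This gives real numbers $c_v$ with $\|(X_v-c_v)P\|=\sqrt\varepsilon\,O(L^{-\infty})$. So $Y_v=(X_v-c_v)(1-P)$ is self-adjoint, annihilates $P$, and still has size $\sqrt\varepsilon$. Lemma~\ref{lem:relative} yields
$$
\pm\Big(U^*H_sU-H_0-\sum_vc_v\Big)\le C\sqrt\varepsilon\,H_0+O(L^{-\infty}).
$$
By the min-max principle, $\lambda_D(s)-\lambda_1(s)=O(L^{-\infty})$. For small $\varepsilon$ and large $L$ we also get $\lambda_{D+1}(s)-\lambda_D(s)\ge3g/2$. By continuity, the assumption on the gap therefore holds on all of $[0,1]$. The spectral projections of $H_s$ form the required path. This proves (i).

Now let $s=1$. For local $O$, the operator $U^*OU$ is localized at the origin with a profile independent of $L$. Approximating it in $B_{\rho_{j_*}/10}(0)$ and using \eqref{eq:transfer} proves (ii).

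In the situation of (iii), the bound \eqref{eq:tails} shows that the terms $h_v(s)$ of the two systems differ by $O(R^{-\infty})$ for $v\in B_{R/10}(0)$. By Appendix~\ref{app:locality}, the two operators $U^*OU$ differ by $O(R^{-\infty})\|O\|$. Let $j$ be the largest index with $\rho_j\le R/100$. Up to an error of the same order, both operators equal one operator supported in $B_{\rho_j/10}(0)$. By (T1) and (T2), its expectation in either $P$ is given, again up to such an error, by the scalar belonging to the common test $\Gamma_{0,j}$.
\end{proof}

\end{document}
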